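# On integer solutions in pencils of Thue equations and plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P(T,X,Y)$ be a generic integer polynomial of degree at least $5$ in $X$ and $Y$. We prove that the integer solutions of $P(t,x,y)=0$ satisfy $\max(|x|,|y|)\le |t|^C$ for all large $|t|$, and that they lie on finitely many curves. The main tool is a version of Roth's theorem, with exponent $9/2+\varepsilon$, in which the target moves through infinitely many number fields. We also prove finiteness results for pencils of binomial Thue equations in which both the parameter and the exponent are unknown.

## 1 Introduction

By a *pencil* we mean an equation $P(t,x,y)=0$, where $P\in\mathbb Z[T,X,Y]$ and $t$ is an integer parameter. Dujella, Győry, Michaud-Jacobs and Pintér [13] found the power values of the pyramidal numbers of order $m\le 50$ by reducing to binomial Thue equations that depend on $m$. The two cases for which they need the modular method involve the pencils

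$$(m-2)x^n-(2m-7)y^n=m-5,\qquad (m-2)x^n-(m-5)y^n=2m-7. \tag{1}$$

Each value of $m$ requires its own computation there. In this paper we ask what holds for all values of the parameter at once, and we obtain an answer for generic pencils of every degree $d\ge5$.

**Theorem 1.** *Let $P\in\mathbb Z[T,X,Y]$ be irreducible in $\mathbb Q[T,X,Y]$ and over the algebraic closure of $\mathbb Q(T)$. Suppose that $P$ has degree $k\ge1$ in $T$ and total degree $d\ge5$ in $X,Y$, and let $F$ be its part of degree $d$ in $X,Y$.*

(i) *Suppose that $F$ is a product of pairwise non-proportional linear forms over $\overline{\mathbb Q}((1/T))$. Then there are $C$ and $t_0$ such that every integer solution of $P(t,x,y)=0$ with $|t|\ge t_0$ satisfies*
$$\max(|x|,|y|)\le |t|^C .$$

(ii) *Suppose that the coefficient $F_k(X,Y)$ of $T^k$ in $F$ is non-zero and has no repeated factor. Then (i) applies, and the integer solutions $(t,x,y)$ lie on finitely many algebraic curves.*

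By Siegel's theorem, only rational curves can contain infinitely many of these solutions. So for large $|t|$, every solution in (ii) belongs to one of finitely many parametric families. Thomas [19] conjectured behaviour of this kind for certain split families of Thue equations.

For a general pencil of Thue equations, Baker's method gives $\max(|x|,|y|)\le\exp(|t|^C)$; see [8]. For general plane curves, Siegel's proof gives no bound. Polynomial bounds have been obtained in two ways.

- The Thue–Siegel method applies when the relevant root has a rational limit as $t\to\infty$, or a limit of small degree. See Bombieri [5], Chudnovsky [9] and Dill [12].
- Amoroso, Masser and Zannier [2] treat pencils of norm form equations by specialising units of a function field.

For a generic pencil $F_k$ is irreducible. The limits of the roots then have full degree $d$, and the field generated over $\mathbb Q(T)$ by a root has no non-constant units.

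For generic $P$ with $k\ge2$, the surface $P=0$ is of log general type, so (ii) is a case of the Lang–Vojta conjecture over $\mathbb Z$. Its boundary in $\mathbb P^1\times\mathbb P^2$ has only two components, whereas the method of Corvaja and Zannier [10] needs more. Similarly, the divisibility theorems of [11] concern several polynomials at once, while we can treat a single irreducible one.

**Corollary.** *Let $f\in\mathbb Z[X,Y]$ be absolutely irreducible of degree $d\ge5$, with squarefree leading form. Let $g\in\mathbb Z[X,Y]$ have degree at most $d$ and not be a constant multiple of $f$. Then the integer pairs with $f(x,y)\mid g(x,y)$ lie on finitely many curves.*

This is Theorem 1(ii) for $P=Tf-g$. The generic member of this pencil is absolutely irreducible because $f$ is.

We call an algebraic function of $T$ *unramified* if all its conjugates over $\mathbb Q(T)$ lie in $\overline{\mathbb Q}((1/T))$. An example is $\sqrt[n]{2+1/T}$. Such a series converges for large $|T|$.

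**Theorem 2.** *Let $\alpha$ be an unramified algebraic function and let $\mu>9/2$. There are $C$ and $t_0$ such that*
$$|\alpha(t)-p/q|\ge |t|^{-C}q^{-\mu}$$
*for all integers $t,p,q$ with $|t|\ge t_0$, $q\ge1$ and $p/q\neq\alpha(t)$.*

In Vojta's theorem on moving targets [20], the targets lie in one number field. Here the field varies with $t$, and the exponent does not depend on its degree.

Finally we let the exponent vary. Let $A,B,R\in\mathbb Z[T]$ be non-zero and have no common zero. Suppose that $\deg A=\deg B=k\ge1$ and $\deg R=k'\le k$, and let $A_k,B_k$ be the leading coefficients of $A,B$. We call an integer solution of

$$A(t)x^n-B(t)y^n=R(t),\qquad n\ge3, \tag{2}$$

*non-trivial* if $A(t)B(t)R(t)\ne0$, $|xy|>1$ and $A_kx^n\neq B_ky^n$.

**Theorem 3.** (i) *In the non-trivial solutions of (2), $n$ is bounded by an effective constant depending only on $A,B,R$.*

(ii) *Only finitely many triples $(x,y,n)$ with $n\ge 2(k+k')+3$ occur in non-trivial solutions of (2).*

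For example, $(t+1)x^n-2ty^n=1$ has only finitely many solutions $(t,x,y,n)$ with $t\neq0,-1$, $|xy|>1$ and $n\ge5$. Bennett [4] solved $(t+1)x^n-ty^n=1$, where the ratio of the coefficients tends to $1$. When $|A_k|\ne|B_k|$, the usual bound is $n\ll\log|t|$, as in [13, Proposition 3.1]. Theorem 3 covers both pencils in (1) for all $m\ge6$ and $n\ge7$ simultaneously.

Our results have limits. Apart from Theorem 3(i) they are ineffective, and they do not cover degrees $3$ and $4$. They do not settle the pyramidal equation for all $m$, since it also leads to equations not of the form (2).

The paper is arranged as follows. In Section 2 we construct twists of algebraic functions, in the spirit of the equivariant Thue–Siegel principle of [7]. In Section 3 we use them in Roth's method, counting conditions as Faltings and Wüstholz do [14], and we deduce Theorems 1(i) and 2. In Section 4 we prove Theorem 1(ii) by a filtration argument modelled on [10]. In Section 5 we prove Theorem 3, using Laurent's interpolation determinants [15].

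## 2 Algebraic functions and their twists

We fix $\overline{\mathbb Q}\subset\mathbb C$ and put $s=1/T$. We write $H$ for the absolute height and $h=\log H$. The *house* of an algebraic number is the largest modulus of its conjugates. The letter $c$ denotes a positive constant, not always the same, which never depends on $t$. We begin with a standard form of Eisenstein's theorem.

**Lemma 2.1.** *Let $Q\in\overline{\mathbb Q}[X,Y]$ have degree at most $d_0$, and let $y=\sum y_j(X-x_0)^j$ be the branch of $Q=0$ through a zero $(x_0,y_0)$ with $Q_Y(x_0,y_0)\ne0$. Suppose that $x_0,y_0$ and the coefficients of $Q$ lie in a number field of degree at most $d_0$ and have height at most $\mathcal H$, where $\mathcal H\ge2$. Then there is a positive integer $q\le\mathcal H^c$ such that each $q^{j+1}y_j$ is an algebraic integer of house at most $\mathcal H^{c(j+1)}$. Here $c=c(d_0)$.*

*Proof.* After translating and clearing denominators, we may assume that $x_0=y_0=0$ and that the coefficients of $Q$ are integral, of house at most $\mathcal H^c$. Put $\beta=Q_Y(0,0)$. The series $Z=y(\beta^2X)/\beta$ satisfies $Z=Q^*(X,Z)$, where
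$$Q^*=Z-\beta^{-2}Q(\beta^2X,\beta Z).$$
This polynomial has integral coefficients and involves only $X$ and monomials of degree at least $2$. Hence $Z$ has integral coefficients.

If $E\ge1$ bounds the houses of the coefficients of $Q^*$, then every conjugate of $EZ(X/E^2)$ is majorised by the convergent solution of $Z=X+\sum_{2\le i+j\le d_0}X^iZ^j$. We take for $q$ the square of the norm of $\beta$, times a denominator of the original $y_0$. ∎

Let $\mathcal F$ be a finite Galois extension of $\mathbb Q(T)$ consisting of unramified functions. It is contained in $K((s))$ for some Galois number field $K$, and after enlarging $\mathcal F$ we may assume that $K\subset\mathcal F$. Put $g=[\mathcal F:K(T)]$. Choose a generator $\alpha_1$ of $\mathcal F$ over $\mathbb Q(T)$ that is integral over $\mathbb Z[T]$, and let $\alpha_1,\dots,\alpha_r$ be its conjugates.

For an integer $t$ with $|t|$ large, put $K_t=K(\alpha_1(t))$. Then $[K_t:K]\le g$. For any fixed non-zero $f\in\mathcal F$ and large $|t|$, the value $f(t)$ is a non-zero element of $K_t$ of height at most $|t|^c$.

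**Lemma 2.2.** *There are positive integers $c_0,c_1$ such that, for large $|t|$, there exist algebraic functions $u_1,\dots,u_g$ of $T$, depending on $t$, with the following properties.*

(a) *They are linearly independent over $\mathbb C(T)$.*

(b) *Their Taylor coefficients of order $i$ at $T=t$ are rational, with denominator dividing $q^{i+1}$, for some positive integer $q\le|t|^c$.*

(c) *We have $s^{c_0}u_l\in K_t[[s]]$. The coefficient of $s^a$ in this series, multiplied by $c_1^{a+1}$, is an algebraic integer of house at most $c^{a+1}|t|^c$.*

(d) *Each $u_l$ is integral over $\mathbb Z[T]$, of degree at most $c$. Its conjugates are bounded by $|t|^c\max(1,|T|)^c$ for all complex $T$.*

*Proof.* Consider the functions
$$\sum_{j=1}^r\alpha_j(t)^{\nu}\,\alpha_j(T)^{\nu'},\qquad 0\le\nu,\nu'<r.$$
The numbers $\alpha_j(t)$ are distinct. By Vandermonde's determinant, the $\mathbb C$-span of these functions therefore contains $1,\alpha_1,\dots,\alpha_1^{g-1}$. These powers are independent over $\mathbb C(T)$, because $K((s))$ and $\mathbb C$ are linearly disjoint over $K$. So we can select $g$ of the functions satisfying (a).

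By implicit differentiation, a Taylor coefficient of $\alpha_j^{\nu'}$ at $t$ is a rational function of $\alpha_j(t)$, with rational coefficients independent of $j$. The $\alpha_j(t)$ are all the roots of a polynomial in $\mathbb Z[Z]$, so the sum over $j$ is rational. Lemma 2.1 bounds its denominator, which gives (b).

Part (c) is Eisenstein's theorem for the fixed series $\alpha_j^{\nu'}$. Part (d) holds because each conjugate of $u_l$ is obtained by permuting the $\alpha_j(t)$ and the $\alpha_j(T)$. ∎

We also need Roth's lemma [6, Lemma 6.3.7].

**Lemma 2.3.** *Let $0\ne\Psi\in\mathbb Z[X_1,\dots,X_\ell]$ have degree at most $d_j\geq1$ in $X_j$, let $\mathbf z\in\mathbb Q^\ell$, and let $0<\sigma\le1/2$. Suppose that $d_{j+1}\le\sigma d_j$ for $j<\ell$ and that $\min_j d_jh(z_j)\ge\sigma^{-1}(h(\Psi)+4\ell d_1)$. Then $\Psi$ has a non-zero Taylor coefficient at $\mathbf z$ whose multi-index satisfies $\sum i_j/d_j\le2\ell\sigma^{1/2^{\ell-1}}$.*

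## 3 Roth's Method

Let $M\in\mathbb Z[T,W,Y]$ be monic of degree $d\ge1$ in $Y$ and irreducible over the algebraic closure of $\mathbb Q(T)$. Let $\omega,\upsilon$ be unramified functions with
$$M(T,\omega,\upsilon)=0,\qquad M_Y(T,\omega,\upsilon)\ne0.$$
For large $|t|$, the polynomial $M(t,W,Y)$ is absolutely irreducible by the Bertini–Noether theorem. Let $y_t(W)$ be its branch through $(\omega(t),\upsilon(t))$. By Lemma 2.1, this branch is holomorphic on a disc $|W-\omega(t)|\le|t|^{-c}$. Taking $c$ large, we also have $M_Y(t,W,y_t(W))\ne0$ on this disc.

**Proposition 3.1.** *Let $\mu>9/2$. There are $C$ and $t_0$ such that no pair $(t,w)\in\mathbb Z\times\mathbb Q$ with $|t|\ge t_0$ satisfies*
$$H(w)>|t|^C,\qquad |w-\omega(t)|\le H(w)^{-\mu/d},\qquad y_t(w)\in\mathbb Q.$$

*Proof.* Choose $\mathcal F$ as in Section 2, containing $\omega$ and $\upsilon$. Define $\eta>0$ by
$$\tfrac23\sqrt{2\mu}=2+4\eta,$$
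and fix an integer $m\ge4\mu[K:\mathbb Q]/\eta^2$. Let $\varepsilon>0$ be small.

If the proposition fails, there are pairs $(t_1,w_1),\dots,(t_m,w_m)$ satisfying the last two conditions for which $\lambda_i=\log|t_i|$ and $h_i=h(w_i)$ satisfy
$$1/\lambda_1\le\varepsilon,\qquad\lambda_i/h_i\le\varepsilon,\qquad h_i/\lambda_{i+1}\le\varepsilon .$$
Let $U$ be sufficiently large in terms of all these data, and put $D_i=\lceil U/\lambda_i\rceil$ and $N_i=\lceil U/h_i\rceil$. From now on $c$ may depend on $m$, but not on $\varepsilon$, $U$ or the pairs. We have

$$D_i\lambda_i,\ N_ih_i\le(1+\varepsilon)U,\qquad\sum_i(D_i+N_i\lambda_i+h_i)\le c\varepsilon U. \tag{3}$$

**Step 1: a single pair.** We drop the index $i$. Let $V$ be the $\mathbb Q$-span of the functions
$$T^{a'}u_l(T)\,W^{b'}y_t(W)^\nu,\qquad 0\le a'<D,\quad 1\le l\le g,\quad 0\le b'<N,\quad 0\le\nu<d.$$
By Lemma 2.2(a) and the irreducibility of $M(t,W,Y)$, these $n=gdDN$ functions are linearly independent over $\mathbb C$. Each $v\in V$ has an expansion

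$$v=T^{D+c_0}\sum_{a,b\ge0}\ell_{ab}(v)\,s^a(W-\omega(t))^b,\qquad \ell_{ab}(v)\in K_t. \tag{4}$$

By Lemmas 2.1 and 2.2(c), there are positive integers $q_{ab}$ such that, for every basis function $v$, the number $q_{ab}\ell_{ab}(v)$ is an algebraic integer of house at most

$$c^{a+1}|t|^{c(N+b+1)}. \tag{5}$$

Define $K$-valued linear forms on $V$ by
$$\ell_{abj}=\operatorname{Tr}_{K_t/K}\bigl(\alpha_1(t)^jq_{ab}\ell_{ab}\bigr),\qquad0\le j<g.$$
Their values on the basis are integral and also obey (5). Moreover $\ell_{ab}$ is a $K_t$-linear combination of the $\ell_{abj}$.

Give $\ell_{ab}$ and $\ell_{abj}$ the weight
$$\tau(a,b)=(a\lambda+b\mu h/d)/U.$$
Comparing with the area of a triangle, the number of triples $(a,b,j)$ of weight at most $\tau$ is at most
$$\frac{gd}{2\mu\lambda h}\,(\tau U+\lambda+\mu h/d)^2\le\frac n{2\mu}(\tau+\eta)^2 .$$

List the forms $\ell_{abj}$ by increasing weight, and retain those that are not $K$-linear combinations of earlier ones. At most $n$ forms are retained, and the $j$th has weight at least $\sqrt{2\mu j/n}-\eta$. Each $\ell_{ab}$ is a linear combination of retained forms of weight at most $\tau(a,b)$.

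**Step 2: the auxiliary function.** Regard $V_1\otimes\dots\otimes V_m$ as a space of functions of $T_1,W_1,\dots,T_m,W_m$. We look for an element $\Phi$ annihilated by every tensor product of retained forms of total weight less than $m(2+2\eta)$. The indices of such a product satisfy
$$\sum_i\sqrt{2\mu j_i/n_i}<m(2+3\eta).$$

If $j$ is uniformly distributed on $\{1,\dots,n\}$, then $\sqrt{2\mu j/n}$ has mean at least $2+4\eta$ and variance at most $2\mu$. By Chebyshev's inequality, the number of equations is therefore at most
$$\frac{2\mu}{m\eta^2}\,n_1\cdots n_m\le\frac{n_1\cdots n_m}{2[K:\mathbb Q]}.$$

These equations involve only $a_i\le cD_i$ and $b_i\le cN_i$. By (3) and (5), their coefficients are integers of $K$ of house at most $e^{c\varepsilon U}$. Siegel's lemma gives a solution $\Phi\ne0$ whose coordinates are rational integers of modulus at most $e^{c\varepsilon U}$. In the expansion of $\Phi$ obtained from (4), all terms of total weight less than $m(2+2\eta)$ vanish.

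**Step 3: an upper bound.** Consider the polydisc
$$|T_i-t_i|\le1,\qquad|W_i-w_i|\le e^{-\mu h_i/d}.$$
On it we have $|s_i|\le2e^{-\lambda_i}$ and $|W_i-\omega(t_i)|\le2e^{-\mu h_i/d}$. The factor $\prod T_i^{D_i+c_0}$ has modulus at most $e^{mU+c\varepsilon U}$. By (3) and (5), the term with indices $(a_i,b_i)_i$ in the remaining series has modulus at most
$$e^{c\varepsilon U}\prod_i2^{-a_i-b_i}\exp\bigl(-(1-c\varepsilon)U\tau_i(a_i,b_i)\bigr).$$
Summing over the terms that do not vanish, we find that on the polydisc

$$\log|\Phi|\le-(1+2\eta)mU+c\varepsilon U. \tag{6}$$

**Step 4: non-vanishing.** By Lemma 2.2(d), and since $M$ is monic, $\Phi$ is integral over $\mathbb Z[T_1,W_1,\dots,T_m,W_m]$, of some degree $J\le c$. Let $\Psi$ be the constant term of its minimal polynomial. Then $\Psi$ is a non-zero polynomial with integer coefficients. Near the point $\mathbf z=(t_1,w_1,\dots,t_m,w_m)$, it equals $\Phi$ times a holomorphic function.

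At all complex points, the conjugates of $\Phi$ are bounded by
$$e^{c\varepsilon U}\prod_i\max(1,|T_i|)^{D_i+c}\max(1,|W_i|)^{N_i+c}.$$
Hence $\Psi$ has degrees at most $2JD_1,2JN_1,\dots,2JD_m,2JN_m$, and $h(\Psi)\le c\varepsilon U$.

Each of these degree bounds is at most $2\varepsilon$ times the preceding one. Its product with the logarithmic height of the corresponding coordinate of $\mathbf z$ is at least $U$. So Lemma 2.3 applies with $\ell=2m$ and $\sigma=c\varepsilon$. It follows that $\Psi$, and therefore $\Phi$, has a non-zero Taylor coefficient at $\mathbf z$ whose orders $j_i$ in $T_i$ and $k_i$ in $W_i$ satisfy
$$\sum_i\Bigl(\frac{j_i}{D_i}+\frac{k_i}{N_i}\Bigr)\le c\delta,\qquad\delta=\varepsilon^{1/4^m}.$$
Let $\beta$ be this coefficient of $\Phi$.

**Step 5: the contradiction.** The point $(w_i,y_{t_i}(w_i))$ is rational, and its coordinates have logarithmic height at most $ch_i$. Apply Lemma 2.1 at this point, together with Lemma 2.2(b). They show that $\beta$ is rational, with denominator at most
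$$\exp\sum_i\bigl(N_ih_i+c(j_i+1)\lambda_i+c(k_i+1)h_i\bigr)\le e^{mU+c\delta U}.$$
Here the term $N_ih_i$ accounts for the powers of $W_i$. On the other hand, (6) and Cauchy's inequality give
$$\log|\beta|\le-(1+2\eta)mU+c\delta U.$$
Together these imply $2\eta m\le c\delta$, which is false for small $\varepsilon$. ∎

*Proof of Theorem 2.* We may assume that $|\alpha(t)-p/q|\le1$, so that $H(p/q)\le|t|^cq$. If $H(p/q)>|t|^C$, apply Proposition 3.1 with $M=Y$, $\omega=\alpha$ and $\upsilon=0$. Otherwise Liouville's inequality gives $|\alpha(t)-p/q|\ge|t|^{-c}$. ∎

*Proof of Theorem 1(i).* After a substitution in $\mathrm{GL}_2(\mathbb Z)$, the coefficient $f(T)$ of $Y^d$ in $P$ is non-zero. The polynomial
$$M=f^{d-1}W^dP\bigl(T,\,1/W,\,Y/(fW)\bigr)$$
is monic in $Y$. It is irreducible over the algebraic closure of $\mathbb Q(T)$, since it defines another chart of the same projective curve.

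By hypothesis, $M(T,0,Y)$ has $d$ distinct roots, all unramified. Their values at $t$ differ by at least $|t|^{-c}$. By Lemma 2.1, for $|w|\le|t|^{-c}$ with $c$ large, the $d$ corresponding branches take distinct values at $w$. They therefore give all the roots of $M(t,w,Y)$.

If $(t,x,y)$ is a solution with $|x|>|t|^C$, then $f(t)y/x$ is a rational root of $M(t,1/x,Y)$. For large $C$ and $|t|$, this contradicts Proposition 3.1 with $\omega=0$, $w=1/x$ and $\mu=d$. Finally, the equation gives $|y|\le|t|^c\max(1,|x|)$. ∎

## 4 The Subspace Method

We use Schmidt's Subspace Theorem [18, Chapter VI] in the following form. If $v_1,\dots,v_n$ are independent linear forms in $n$ variables with algebraic coefficients and $\delta>0$, then the non-zero $\mathbf x\in\mathbb Z^n$ with $\prod|v_j(\mathbf x)|<\|\mathbf x\|^{-\delta}$ lie in finitely many proper rational subspaces.

*Proof of Theorem 1(ii).* We may assume that $F_k(0,1)\ne0$. The polynomial $s^kw^dP(1/s,1/w,z/w)$ has degree $d$ in $z$, and at $s=w=0$ it reduces to the separable polynomial $F_k(1,z)$. Near the origin, its roots are therefore $d$ convergent series $z_j\in\overline{\mathbb Q}[[s,w]]$ with distinct constant terms. Setting $w=0$ verifies the hypothesis of (i).

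Suppose the solutions do not lie on finitely many curves. By a diagonal argument, there is a sequence of solutions along which each polynomial in $\mathbb Q[T,X,Y]$ not divisible by $P$ vanishes only finitely often. In particular $|t|,|x|\to\infty$, and so $|y|\le c|x|$.

The coefficient of $T^k$ in $P$ is eventually non-zero along the sequence, so $|t|\le c|x|^d$. By (i), $|x|\le|t|^C$. Passing to a subsequence and renumbering the $z_j$, we obtain
$$\frac{\log|t|}{\log|x|}\to\rho\in(0,\infty),\qquad y/x=z_1(1/t,1/x).$$

Let $N$ be large, and put $D=\lceil N/\rho\rceil$ and $n=dDN$. Let $V$ be the $\overline{\mathbb Q}$-span of the $n$ monomials $T^aX^bY^\nu$ with $0\le a<D$, $0\le b<N$ and $0\le\nu<d$. The map
$$v\longmapsto s^Dw^{N+d}\,v(1/s,1/w,z_1/w)\in\overline{\mathbb Q}[[s,w]]$$
is injective on $V$, because $P$ is irreducible of degree $d$ over $\overline{\mathbb Q}(T,X)$.

Order the monomials $s^aw^b$ by the weight $\rho a+b$, breaking ties arbitrarily. Choose a basis $v_1,\dots,v_n$ of $V$ whose images have distinct lowest monomials, of weights $\tau_1\le\dots\le\tau_n$. At most $(\tau+\rho+1)^2/(2\rho)$ monomials have weight at most $\tau$, so $\tau_j\ge\sqrt{2\rho j}-\rho-1$. Since $\frac23\sqrt{2d}>2$, for large $N$ we get
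$$\frac1n\sum_j\tau_j\ge\tfrac23\sqrt{2d}\,N-\rho-1\ge\rho D+N+d+1.$$

Fix such an $N$. Along the sequence, $|v_j(t,x,y)|\le|x|^{\rho D+N+d-\tau_j+o(1)}$, and hence
$$\prod_j|v_j(t,x,y)|\le|x|^{-n+o(1)}.$$
The $v_j$ are independent linear forms in the integer vector $(t^ax^by^\nu)$, whose norm is at most $|x|^c$. By the Subspace Theorem, some non-zero $v\in V$ with rational coefficients vanishes at infinitely many terms of the sequence. As $\deg_Yv<d$, it is not divisible by $P$. This is a contradiction. ∎

## 5 Binomial Thue equations

We use two results from transcendence theory. The first is a special case of [3]. If $\beta,\gamma$ are positive rationals, $n\ge2$ and $\beta\gamma^n\ne1$, then

$$\log|\log\beta+n\log\gamma|\ge-c\,(1+h(\beta))(1+h(\gamma))\log n. \tag{7}$$

The second is Philippon's zero estimate [16, Théorème 2.1] for $G=\mathbb C^2\times\mathbb C^*$. Let $\Sigma\subset G$ be a finite set containing the identity. Suppose that a non-zero polynomial of partial degrees at most $D_1,D_2,L\geq1$ vanishes on $\Sigma+\Sigma+\Sigma$. Then there is a connected algebraic subgroup $G'\ne G$ with

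$$\#(\Sigma\bmod G')\cdot\deg G'\le c\,D_1D_2L. \tag{8}$$

Here the degree is taken in $(\mathbb P^1)^3$ with respect to $\mathcal O(D_1,D_2,L)$. Both constants are absolute and effective.

*Proof of Theorem 3(i).* All constants will be effective and depend only on $A,B,R$. We assume that $n$ is large.

If $|x|=|y|$, then $|x|^n=|R(t)|/|A(t)\pm B(t)|$, where $A_k\pm B_k\ne0$. This quotient is bounded, and so is $n$. We may therefore assume that $\gamma=|x/y|\ne1$. Put
$$h=\log\max(|x|,|y|),\quad\lambda=\log(|t|+2),\quad r=|A_k/B_k|,\quad\xi=|A(t)/B(t)|/r,$$
and let $\Lambda=\log r+\log\xi+n\log\gamma$. Then
$$0<|\Lambda|\le ce^{-nh},\quad|\log\xi|\le ce^{-\lambda},\quad|\log\gamma|\le c/n,\quad h(\xi)\le c\lambda,\quad h(\gamma)\le h.$$
Apply (7) first with $\beta=r\xi$ and then with $\beta=r$, noting that $r\gamma^n\ne1$ for large $n$. This gives

$$\frac n{c\log n}\le\lambda\le ch\log n. \tag{9}$$

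Set $L=\lfloor n^{1/10}\rfloor$, $U=L^8h$, and
$$D_1=\lfloor U/\lambda\rfloor,\quad D_2=\lfloor U\rfloor,\quad S_1=\lfloor U/L^2\rfloor,\quad S_2=\lfloor U/(L^2\lambda)\rfloor,\quad S_3=L^6.$$
By (9), these integers are all large, and $\lambda\ge L^9$. Let $\Sigma$ consist of the points
$$(j-i,\ l-ni,\ r^i\xi^j\gamma^l),\qquad0\le i\le S_1,\quad 0\le j\le S_2,\quad 0\le l\le S_3.$$

We claim that (8) fails for every $G'$. Such a subgroup is $V\times\{1\}$ or $V\times\mathbb C^*$, for a subspace $V\subset\mathbb C^2$ with coordinates $X_1,X_2$. Note that $S_3<n$.

- If $V=\mathbb C^2$, the degree is $2D_1D_2$. There are at least $S_3$ classes, since $\gamma\ne1$.
- If $V=0$, there are at least $S_1S_2S_3$ classes.
- If $V$ is the line $X_2=0$, the degree is at least $D_1$. There are at least $S_1S_3$ classes.
- If $V$ is a line $X_1=\beta X_2$, the degree is at least $D_2$. The form $j+(n\beta-1)i-\beta l$ takes at least $S_1$ values if $\beta\ne1/n$, and at least $S_2S_3$ values if $\beta=1/n$.

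In each case the left side of (8) is at least $D_1D_2L^2/c$, which proves the claim.

Now evaluate the polynomials $\binom{X_1}{k_1}\binom{X_2}{k_2}Z^{k_3}$, with $k_1\le D_1$, $k_2\le D_2$ and $k_3\le L$, at the points of $\Sigma+\Sigma+\Sigma$. By the claim, the resulting matrix has a non-zero minor $\Delta$ of order
$$\mathcal N=(D_1+1)(D_2+1)(L+1)\ge LU^2/\lambda.$$
Its entries have a common denominator at most $\exp\bigl(3L(S_1h(r)+S_2h(\xi)+S_3h)\bigr)\le e^{cU}$. Hence

$$\log|\Delta|\ge-c\,\mathcal NU. \tag{10}$$

The entry at the point with indices $(i,j,l)$ is $\phi(j-i,\,l-ni,\,i)$, where
$$\phi(X_1,X_2,X_3)=\binom{X_1}{k_1}\binom{X_2}{k_2}\exp\bigl(k_3(X_1\log\xi+X_2\log\gamma+X_3\Lambda)\bigr).$$
Put $p=\lfloor\lambda/2\rfloor$ and $p'=\lfloor nh/2\rfloor$. Replacing the three arguments by $\zeta^pX_1,\zeta X_2,\zeta^{p'}X_3$ gives an entire function $\Delta(\zeta)$ with $\Delta(1)=\Delta$.

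Expand the rows in power series. The order of $\Delta(\zeta)$ at $0$ is then at least the sum of the $\mathcal N$ smallest values of $pa+b+p'b'$, taken over distinct triples of non-negative integers $(a,b,b')$. Let $\tau=U\sqrt L/4$. Since $p'>\tau$, at most $(\tau/p+1)(\tau+1)\le\mathcal N/2$ triples have value at most $\tau$. So the order is at least $\mathcal N\tau/2$.

At our points, $|X_1|,|X_3|\le cU/L^2$ and $|X_2|\le cnU/L^2$. On $|\zeta|=2$ the exponential factor is therefore at most $e^{cU}$. For $k\le D$ we have $|\binom zk|\le(e(|z|+D+1)/D)^D$, so the two binomial factors are at most $e^{cU}$ and $e^{cU\log n}$. Since $\log\mathcal N\le cU$, Schwarz's lemma gives
$$\log|\Delta|\le c\,\mathcal NU\log n-\tfrac{\log2}8\,\mathcal NU\sqrt L.$$
Comparing with (10) yields $\sqrt L\le c\log n$, so $n$ is bounded. ∎

*Proof of Theorem 3(ii).* By (i), we may fix $n\ge2(k+k')+3\ge5$. Theorem 1(ii) applies to $AX^n-BY^n-R$. It therefore suffices to show that $x$ and $y$ are constant on any irreducible curve containing infinitely many non-trivial solutions.

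On such a curve $t$ is non-constant, by Thue's theorem. By Siegel's theorem, in the form given in [1], the normalisation of the curve is $\mathbb P^1\setminus S$, where $S$ consists of one point or of two points conjugate over $\mathbb Q$. Put $\sigma=|S|$. Each of $t,x,y$ has the same order at all points of $S$.

Let $\tau\ge1$ be the order of the poles of $t$, and suppose that $x$ or $y$ is non-constant. By (2), both then have poles of the same order $\nu\ge1$. The function
$$\phi=\frac{A(t)x^n}{B(t)y^n}=1+\frac{R(t)}{B(t)y^n}$$
is non-constant, and $\phi-1$ vanishes to order $n\nu+(k-k')\tau$ at each point of $S$.

It follows that $(x/y)^n-B_k/A_k$ vanishes on $S$ to order at least $\min(\tau,n\nu)$. This function is not identically zero, as the solutions are non-trivial. Since $x/y$ has degree at most $\sigma\nu\le2\nu$, we conclude that $\tau\le2\nu$.

The differential $d\phi/\phi$ has at most $2\sigma(\nu+k\tau)$ poles, all simple. Counting its zeros on $S$ gives
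$$\sigma\bigl(n\nu+(k-k')\tau-1\bigr)\le2\sigma(\nu+k\tau)-2.$$
As $\sigma\le2$, we get $n\nu\le2\nu+(k+k')\tau\le(2+2(k+k'))\nu$. This contradicts the choice of $n$. ∎

We end by returning to pyramidal numbers. In cases (II) and (III) of [13, Section 4], a solution gives coprime positive integers $x,y$ satisfying one of the equations (1). For $m\ge6$, the pair $(1,1)$ satisfies neither equation, so the solution is non-trivial. No positive pair satisfies either equation identically in $m$, so $(x,y,n)$ determines $m$. By Theorem 3, these two cases contribute only finitely many perfect powers in total, over all orders $m\ge6$ and all prime exponents $n\ge7$.
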